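\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\A{\mathcal{A}}
\def\U{\mathcal{U}}
\def\T{\mathcal{T}}
\def\LL{\mathcal{L}}
\def\NN{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\tB{\widetilde{B}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[A positive cluster multiplication theorem]
{A positive cluster multiplication theorem for skew-symmetrizable quantum cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a multiplication theorem with structure constants in $\NN[q^{\pm\frac12}]$ for three classes of skew-symmetrizable quantum cluster algebras: those of class $\mathcal P$, which include all acyclic ones, those of rank three, and those whose symmetrizers have ratios that are powers of one prime. Laurent positivity in every seed follows. Every acyclic quantum cluster algebra thereby has a bar-invariant basis which contains the cluster monomials and has positive structure constants. We determine this basis in type $A_2^{(2)}$, and show by an example that the triangular basis can have negative structure constants.
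\end{abstract}

\maketitle

\section{Introduction}

Cluster algebras, due to Fomin and Zelevinsky \cite{FZ}, and their quantizations, due to Berenstein and Zelevinsky \cite{BZ}, are expected to have bases which contain the cluster monomials and multiply with positive coefficients. The first examples came from the multiplication formulas of Sherman and Zelevinsky in rank two \cite{SZ} and of Caldero and Keller in finite type \cite{CK}. At $q=1$, Laurent positivity was proved in \cite{LS} for skew-symmetric matrices and in \cite{GHKK}, together with positivity of theta bases, for skew-symmetrizable ones.

In the quantum setting, Ding and Xu \cite{DX} found positive multiplication formulas for the Kronecker quiver. Bai, Chen, Ding and Xu \cite[Theorem 3.3]{BCDX} treated the valued quiver $A_2^{(2)}$. They expanded the product of a cluster variable with a cluster variable, or with a Chebyshev element, in a basis $\mathcal B$, and found coefficients in $\NN[q^{\pm\frac12}]$. Type $A_2^{(1)}$ is treated in \cite{YCDX}. Chen, Ding and Zhang \cite{CDZ} proved a homological multiplication theorem for acyclic valued quivers, but it is not a positive expansion in a basis.

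For skew-symmetric matrices, quantum positivity is settled. Kimura and Qin \cite{KQ} constructed positive bases in the acyclic case, Davison \cite{Dav} proved Laurent positivity, and Davison and Mandel \cite{DM} proved that quantum theta bases have positive structure constants. Beyond this case, the general results known to us concern Laurent expansions. Huang \cite{Hu} proved Laurent positivity for orbifolds. Tang \cite{T1} proved it in rank three, using the mutation-acyclic case from a manuscript announced there. For the rank two algebras $\A_q(b,c)$ with $b\mid c$ or $c\mid b$, Tang \cite{T2} also proved positivity of the wall-crossing maps and of the quantum greedy elements. Some such restriction is necessary, since the greedy basis of $\A_q(2,3)$ is not positive \cite[Section 3]{LLRZ}. Lee, Li, Rupel and Zelevinsky \cite[Section 5]{LLRZ} asked for a strongly positive basis of every $\A_q(b,c)$, and conjectured that the triangular basis of \cite{BZ14} is one.

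In this paper we prove a positive multiplication theorem, for arbitrary pairs of basis elements, under any one of the following hypotheses on the $n\times n$ exchange matrix $B$ and its symmetrizer $(d_1,\dots,d_n)$.
\begin{enumerate}
\item[(a)] $B$ is in the class $\mathcal P$, that is, it is built from rank one by mutations and triangular extensions. All mutation-acyclic matrices are in $\mathcal P$.
\item[(b)] $n=3$.
\item[(c)] All ratios $d_i/d_j$ are integral powers of one prime.
\end{enumerate}
Frozen variables and the quantization are arbitrary. Theorem \ref{main} gives a linearly independent set $\LL$ in the upper quantum cluster algebra which is invariant under mutation, contains the cluster monomials, and has structure constants in $\NN[q^{\pm\frac12}]$. To our knowledge, even the resulting Laurent positivity is new in the generality of (a) or (c). For instance, (c) covers every matrix, of any rank, with all $d_i\in\{1,2\}$. The proof is elementary and uses none of the positivity theorems above.

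In the last section we show that, in the acyclic case, $\LL$ is a bar-invariant basis of the quantum cluster algebra, and we express its structure constants through ranks of explicit matrices. This solves the existence problem of \cite{LLRZ} for all $(b,c)$. Their conjecture on the triangular basis turns out to fail for $(2,3)$. In type $A_2^{(2)}$ we identify $\LL$ and obtain a sharper form of the positivity of products of cluster variables in \cite{BCDX}. Unlike \cite{BCDX}, we do not give closed formulas for the constants. We also leave open the matrices satisfying none of (a), (b), (c).

Our method uses bimodules over a shuffle algebra. For quivers, this algebra is the spherical part of the cohomological Hall algebra of Kontsevich and Soibelman \cite{KS2}. The closest earlier work is that of Gaiotto, Grygoryev and Li \cite{GGL}. They proposed, and tested in examples, that framed quivers give bimodules over this algebra which are free on one side and whose tensor products model the products of line defects. We prove statements of this kind for valued quivers. Several ingredients are borrowed. The weighted polynomials resemble the parameters of quiver Hecke algebras \cite{Rou}, and the twisted derivations follow Lusztig \cite{Lu}. The freeness argument adapts the usual one for relative Hopf modules, cf.\ \cite{Tak}. Mutation is written as conjugation by a quantum dilogarithm as in \cite{FG,KS1}. The class $\mathcal P$ comes from \cite{KS1}, and our notion of nondegeneracy imitates \cite{DWZ}.

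\section{Preliminaries}

Put $v=q^{\frac12}$, $\NN=\ZZ_{\ge0}$ and $[a]_+=\max(a,0)$, applied entrywise to vectors. We follow \cite{BZ} for quantum cluster algebras.

Let $(\Lambda,\tB)$ be a compatible pair. Thus $\tB=(b_{ij})$ is an $m\times n$ integer matrix with columns $b_1,\dots,b_n$ and principal part $B$, and $\Lambda$ is an integral skew-symmetric form on $\ZZ^m$ with
$$\Lambda(b_i,g)=d_ig_i\qquad(g\in\ZZ^m)$$
for positive integers $d_i$. Then $\tB$ has rank $n$ and $d_ib_{ij}=-d_jb_{ji}$. The quantum torus $\T$ has the $\ZZ[v^{\pm1}]$-basis $X^g$, with $X^gX^h=v^{\Lambda(g,h)}X^{g+h}$. Its bar-involution is the anti-automorphism $v^rX^g\mapsto v^{-r}X^g$. Let $\widehat\T$ be the ring of series $\sum c_\mu X^\mu$, with $c_\mu\in\mathbb Q((v))$, supported on finitely many translates of $\tB\NN^n$.

Fix $k\le n$. For $g\in\ZZ^m$ define $g'$ by
\begin{equation}\label{gmut}
g'_k=-g_k,\qquad g'_i=g_i+[b_{ik}]_+[g_k]_+-[-b_{ik}]_+[-g_k]_+\quad(i\ne k).
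\end{equation}
The mutated matrix $\tB'$ has $k$th column $-b_k$, and its other columns are obtained from those of $\tB$ by \eqref{gmut}. Let $\phi$ be the linear map with $\phi(e_k)=-e_k+[-b_k]_+$ and $\phi(e_i)=e_i$ for $i\neq k$. The mutated form is $\Lambda'=\phi^*\Lambda$, and the new cluster variable is $X'_k=X^{\phi(e_k)}+X^{\phi(e_k)+b_k}$. One has
\begin{equation}\label{phig}
\phi(g')=g+[g_k]_+b_k,\qquad \phi(b_k)=b_k.
\end{equation}
We also write $\phi$ for the isomorphism of tori $(X')^\mu\mapsto X^{\phi(\mu)}$.

Frozen variables are inverted throughout. The quantum cluster algebra is denoted by $\A$, and the intersection of the tori of all seeds by $\U$. If $B$ is acyclic, then $\A=\U$ \cite[Theorems 5.1 and 7.5]{BZ}. A cluster monomial is an element $X^g$ of the torus of some seed with $g_1,\dots,g_n\ge0$.

\subsection*{Kernels}
Let $\FF$ be a field. A variable of \emph{colour} $i$ has degree $d_i$. A \emph{kernel} is a family of homogeneous polynomials $\zeta_{ij}(x,y)\in\FF[x,y]$, for $1\le i,j\le n$, with $x$ of colour $i$ and $y$ of colour $j$, such that:
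\begin{itemize}
\item $\zeta_{ii}=1$, $\zeta_{ij}(x,0)\ne0$ and $\zeta_{ij}(0,y)\ne0$;
\item $\zeta_{ij}(x,y)$ and $\zeta_{ji}(y,x)$ are coprime, and $\deg\zeta_{ij}-\deg\zeta_{ji}=d_ib_{ij}$.
\end{itemize}
The leading coefficient of $\zeta_{ij}$ in either variable is thus a nonzero constant. We drop the indices when the colours are clear. The kernel is \emph{reduced} if, for all $i,j$, one of $\zeta_{ij},\zeta_{ji}$ is constant. An example is $\zeta_{ij}=x^{b_{ij}}-y^{-b_{ji}}$ for $b_{ij}>0$, and $\zeta_{ij}=1$ otherwise.

Let $\zeta$ be reduced. For $i,j\ne k$, the resultant
$$R_{ij}(x,y)=\Res_z\big(\zeta_{ik}(x,z),\zeta_{kj}(z,y)\big)$$
is homogeneous of degree $d_i[b_{ik}]_+[b_{kj}]_+$, and $R_{ij}(x,0)$ and $R_{ij}(0,y)$ are nonzero. The \emph{mutation} $\zeta'$ of $\zeta$ at $k$ is defined, up to nonzero constants, by
$$\zeta'_{ik}(x,z)=\zeta_{ki}(z,x),\qquad \zeta'_{ki}(z,x)=\zeta_{ik}(x,z),$$
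and, for distinct $i,j\neq k$, by writing in lowest terms
\begin{equation}\label{zmut}
\frac{\zeta'_{ij}(x,y)}{\zeta'_{ji}(y,x)}=\frac{\zeta_{ij}(x,y)R_{ij}(x,y)}{\zeta_{ji}(y,x)R_{ji}(y,x)}.
\end{equation}
Comparing degrees shows that $\zeta'$ is a kernel for $\tB'$. If it is reduced, its mutation at $k$ is $\zeta$, because $R'_{ij}(x,y)$ is proportional to $R_{ji}(y,x)$. We call $\zeta$ \emph{nondegenerate} if it is reduced and stays reduced along every sequence of mutations.

\subsection*{Shuffle algebras}
Let $\zeta$ be any kernel. For $\nu\in\NN^n$ take variables $x_{i,1},\dots,x_{i,\nu_i}$ of colour $i$, and let $\Alt=\sum_w\operatorname{sgn}(w)w$, summed over the colour-preserving permutations. The image of $\Alt$ on Laurent polynomials is
$$\Sh_\nu=\bigotimes_i{\textstyle\bigwedge^{\nu_i}}\FF[x^{\pm1}].$$
The space $\Sh=\bigoplus_\nu\Sh_\nu$ is an associative algebra, in which $f*h$ is the signed sum, over all shuffles, of
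$$f(x')\,h(x'')\prod_{s\in x',\,t\in x''}\zeta(s,t).$$
Write $\theta_{i,r}=x_{i,1}^r\in\Sh_{e_i}$. If $x_1,\dots,x_l$ are the variables, listed with colours $i_1,\dots,i_l$, then
\begin{equation}\label{word}
\theta_{i_1,r_1}*\dots*\theta_{i_l,r_l}=\pm\Alt\Big(\prod_ax_a^{r_a}\prod_{a<b}\zeta(x_a,x_b)\Big).
\end{equation}

Let $N$ be the subalgebra generated by the $\theta_{i,r}$ with $r\ge0$, and let $N_+=\bigoplus_{\nu\ne0}N_\nu$. For $g\in\ZZ^m$, multiplication by $x^g=\prod x_{i,a}^{g_i}$ is an automorphism $\tau_g$ of $\Sh$. Our basic object is the $N$-bimodule
$$W_g=\tau_g(N)*N,\qquad a\cdot f\cdot a'=\tau_g(a)*f*a'.$$
We give a homogeneous $f\in W_g\cap\Sh_\nu$ the \emph{weight} $\mu=g+\tB\nu$ and the \emph{$v$-degree}
\begin{equation}\label{vdeg}
r=2\deg f-\sum_{i,j}\nu_i\nu_j\deg\zeta_{ij}+\sum_id_i\nu_i(1-g_i),
\end{equation}
and put $|f|=v^rX^\mu$. This grades $W_g$, and in particular $N=W_0$, by the group $\Gamma=\{v^rX^\mu\}$. The identities $\deg\zeta_{ij}-\deg\zeta_{ji}=\Lambda(b_i,b_j)$ and $\deg x^g=\Lambda(\tB\nu,g)$ give $|a\cdot f\cdot a'|=|a|\,|f|\,|a'|$.

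For a $\Gamma$-graded space $M$ put $\chi(M)=\sum_{\gamma\in\Gamma}(\dim M_\gamma)\gamma$. For a right $N$-module $M$ put $M^\circ=M/MN_+$. We define
\begin{equation}\label{Lg}
L_g=\chi(W_g^\circ)=\sum_{\nu\in\NN^n}\ell_{g,\nu}X^{g+\tB\nu}\in\widehat\T,\qquad G=\{g\mid\dim W_g^\circ<\infty\}.
\end{equation}
Each $\ell_{g,\nu}$ has nonnegative integer coefficients, and $\ell_{g,0}=1$. By \eqref{word}, rescaling the $\zeta_{ij}$ changes neither $W_g$ nor $L_g$. If $g_1,\dots,g_n\ge0$, then $W_g=N$ as a right module, so $L_g=X^g$.

\section{Cluster multiplication theorem and positive bases}

We first show that the $L_g$ multiply positively. We then compare them under mutation, and finally construct nondegenerate kernels.

Let $z$ have colour $i$. For $f\in\Sh_\nu$ put
$$\psi_if=(-1)^{\nu_i}f\prod_s\frac{\zeta(z,s)}{\zeta(s,z)},\qquad
\partial_if=\frac{f|_{x_{i,\nu_i}=z}}{\prod_{s\ne x_{i,\nu_i}}\zeta(s,z)},$$
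where $s$ runs over the variables of $f$, and $\partial_if=0$ if $\nu_i=0$. Expanding at $z=\infty$ gives maps $\Sh\to\Sh((z^{-1}))$. Sorting the shuffles according to the factor which receives the last variable of colour $i$, we get
\begin{equation}\label{leib}
\psi_i(fh)=\psi_i(f)\psi_i(h),\qquad\partial_i(fh)=f\,\partial_i(h)+\partial_i(f)\psi_i(h),
\end{equation}
where products are shuffle products. Since $\partial_i\theta_{j,r}=\delta_{ij}z^r$, the coefficients of $\psi_i$ and $\partial_i$ preserve $N$.

For each $\nu$ choose a sequence $i_1,\dots,i_l$ in which $i$ occurs $\nu_i$ times. Put $\partial^\nu=\partial_{i_1}\cdots\partial_{i_l}$, with separate variables $z_1,\dots,z_l$. For $f\in\Sh_\nu$, the series $\partial^\nu f$ is an expansion of $f(z_1,\dots,z_l)/\prod_{a<b}\zeta(z_a,z_b)$. Hence
\begin{equation}\label{inj}
\partial^\nu\text{ is injective on }\Sh_\nu.
\end{equation}

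\begin{lemma}\label{free}
Let $M$ be a $\Gamma$-graded right $N$-module whose weights lie in finitely many translates of $\tB\NN^n$. Suppose that linear maps $\partial_i:M\to M((z^{-1}))$ satisfy
$$\partial_i(wa)=w\,\partial_i(a)+\partial_i(w)\psi_i(a)\qquad(w\in M,\ a\in N).$$
Then $M\cong M^\circ\otimes N$ is free. In particular $\chi(M)=\chi(M^\circ)\chi(N)$ if $\chi(M)\in\widehat\T$.
\end{lemma}
\begin{proof}
Lift a homogeneous basis of $M^\circ$ to homogeneous elements $w_t\in M$. They generate $M$, by induction on the weight. Let $a\in N_\lambda$. By the Leibniz rule, $\partial^\nu(w_ta)$ is a sum of terms with coefficients in $MN_{\lambda-\kappa}$, where $\kappa\le\nu$ counts the derivations applied to $a$. So modulo $MN_+$ it vanishes unless $\lambda\le\nu$, and it equals $w_t\,\partial^\nu a$ if $\lambda=\nu$.

Suppose that $\sum w_ta_t=0$ is a nontrivial homogeneous relation, with $0\neq a_t\in N_{\lambda_t}$. Take $\nu$ minimal among the $\lambda_t$. Applying $\partial^\nu$ gives $\sum_{\lambda_t=\nu}w_t\,\partial^\nu a_t\equiv0$ modulo $MN_+$. So these $\partial^\nu a_t$ vanish, contrary to \eqref{inj}.
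\end{proof}

By a \emph{Hopf bimodule} we mean a $\Gamma$-graded $N$-bimodule $M$, with $\chi(M)\in\widehat\T$, equipped with linear maps $\psi_i,\partial_i:M\to M((z^{-1}))$ subject to two conditions.
\begin{enumerate}
\item[(H1)] The rules \eqref{leib} hold when one factor is in $N$ and the other is in $M$.
\item[(H2)] If $w$ is homogeneous of weight $\mu$, then $\partial_iw$ has coefficients of weight $\mu-b_i$, and
$$\psi_iw=z^{\mu_i}(c_{i,\mu}w+w_1z^{-1}+w_2z^{-2}+\cdots).$$
Here $c_{i,\mu}\in\FF^\times$, and the $w_j$ have weight $\mu$ and larger $v$-degree than $w$.
\end{enumerate}
Graded sub-bimodules stable under the $\psi_i$ and $\partial_i$, and quotients by them, are Hopf bimodules. Since $\partial_i\tau_g=z^{g_i}\tau_g\partial_i$, the maps $z^{g_i}\psi_i$ and $\partial_i$ make $W_g$ a Hopf bimodule. By Lemma \ref{free},
\begin{equation}\label{ratio}
L_g=\chi(W_g)\chi(N)^{-1}.
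\end{equation}

\begin{lemma}\label{filt}
If $M$ is a Hopf bimodule with $\dim M^\circ<\infty$, then $\chi(M^\circ)$ is a finite sum of elements $v^rL_p$ with $r\in\ZZ$ and $p\in G$.
\end{lemma}
\begin{proof}
We use induction on $\dim M^\circ$, and may assume $M\ne0$. Let $p$ be a weight of $M$ which is minimal for the order defined by $\tB\NN^n$. Its weight space embeds in $M^\circ$, so it contains a homogeneous $\xi\ne0$ of maximal $v$-degree $r$. By (H2), $\partial_i\xi=0$ and $\psi_i\xi=c_iz^{p_i}\xi$ with $c_i\in\FF^\times$. Therefore
\begin{equation}\label{xi}
\begin{aligned}
\psi_i(a\xi a')&=c_iz^{p_i}\psi_i(a)\,\xi\,\psi_i(a'),\\
\partial_i(a\xi a')&=a\,\xi\,\partial_i(a')+c_iz^{p_i}\partial_i(a)\,\xi\,\psi_i(a').
\end{aligned}
\end{equation}
In particular $M'=N\xi N$ is a Hopf sub-bimodule.

Let $W$ be obtained from $W_p$ by raising $v$-degrees by $r$, multiplying the left action of $N_\nu$ by $\prod c_i^{\nu_i}$, and multiplying $\psi_i$ by $c_i$. This is a Hopf bimodule, and its generator $1$ also satisfies \eqref{xi}.

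Suppose that $\sum a_t\xi a'_t=0$, with all terms of weight $p+\tB\nu$. By \eqref{xi}, $\partial^\nu$ sends $\sum a_t\xi a_t'$ and $\sum a_t\cdot1\cdot a'_t$ to the same scalar series times $\xi$ and $1$, respectively. That series is zero, so $\sum a_t\cdot1\cdot a'_t=0$ by \eqref{inj}. Thus $\xi\mapsto1$ defines a surjection $\pi:M'\to W$ of graded bimodules, and it commutes with the $\psi_i$ and $\partial_i$.

Now $\chi(M)=\chi(M/M')+\chi(W)+\chi(\ker\pi)$. Applying Lemma \ref{free} to all four modules gives
$$\chi(M^\circ)=\chi((M/M')^\circ)+v^rL_p+\chi((\ker\pi)^\circ).$$
All terms have nonnegative coefficients. Hence $p\in G$, and the induction hypothesis applies to $M/M'$ and $\ker\pi$.
\end{proof}

\begin{proposition}\label{prod}
For any kernel and any $g,h\in G$, the product $L_gL_h$ is a finite $\NN[v^{\pm1}]$-linear combination of the $L_p$ with $p\in G$. Moreover $g+h\in G$.
\end{proposition}
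\begin{proof}
On $M=W_g\otimes_NW_h$ put $|w\otimes w'|=|w|\,|w'|$ and
$$\psi_i(w\otimes w')=\psi_iw\otimes\psi_iw',\qquad\partial_i(w\otimes w')=w\otimes\partial_iw'+\partial_iw\otimes\psi_iw'.$$
By (H1) for the two factors, these maps are well defined and satisfy (H1). Condition (H2) holds because the leading constant of $\psi_i$ on $\Sh_\nu$ is multiplicative in $\nu$. Since $W_g$ is free on the right, $M^\circ=W_g\otimes_NW_h^\circ$ has character $L_gL_h$. Now apply Lemma \ref{filt}. The lowest exponent $g+h$ can only come from $p=g+h$.
\end{proof}

The next proposition is the main step. Primes refer to the seed and the kernel mutated at $k$. Put
$$E_\pm=\prod_{j\ge0}\big(1+v^{(2j+1)d_k}X^{\pm b_k}\big).$$

\begin{proposition}\label{mut}
Let $\zeta$ be reduced; $\zeta'$ need not be. For each $g\in\ZZ^m$ there is a series $H_g$ such that
$$\chi(W_g)=E_+H_g,\qquad\phi\big(\chi(W'_{g'})\big)=H_gE_-.$$
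It is supported on the vectors $g+\tB\nu$ with $\nu\in\NN^n$ and $\nu_k\le[g_k]_++\sum_j[b_{kj}]_+\nu_j$.
\end{proposition}
\begin{proof}
Fix the $\nu_i$ with $i\ne k$, and let $\nu_k$ vary.

\emph{Step 1: a description of the two spaces.}
Let $A$ be the polynomial ring in the variables of colours other than $k$. Let $\Sigma$ consist of these variables and one extra symbol $\bullet$. For a variable $s$ of any colour $i$, set
$$\zeta(s,\bullet)=s^{[g_i]_+},\qquad\zeta(\bullet,s)=s^{[-g_i]_+}.$$
Multiply $W_g$ by $x^{[-g]_+}$. It is then spanned by the expressions \eqref{word} with all $r_a\geq0$, where $\bullet$ is inserted once in the list and takes part in the product of kernels. The position of $\bullet$ separates the letters of $\tau_g(N)$ from those of $N$. Treat $W'_{g'}$ in the same way.

Let $z$ have colour $k$. For $s\in\Sigma$, let $O_s,T_s\in A[z]$ be the monic multiples of $\zeta(z,s)$ and $\zeta(s,z)$. As $\zeta$ is reduced,
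\begin{equation}\label{one}
O_s=1\text{ or }T_s=1\qquad\text{for each }s\in\Sigma.
\end{equation}
Put $O=\prod O_s$, $T=\prod T_s$, $\alpha=\deg_zO$ and $\beta=\deg_zT$. For an ordering $\sigma=(s_1,\dots,s_l)$ of $\Sigma$, write $O_a=O_{s_a}$ and $T_a=T_{s_a}$, and put
$$\zeta_\sigma=\prod_{a<b}\zeta(s_a,s_b),\qquad R_\sigma=\prod_{a<b}\Res_z(T_a,O_b),$$
$$P_t=T_1\cdots T_t\,O_{t+1}\cdots O_l,\qquad P'_t=O_1\cdots O_t\,T_{t+1}\cdots T_l\qquad(0\le t\le l).$$
A letter of colour $k$ placed after exactly $t$ elements of $\Sigma$ contributes the factor $P_t$ for $\zeta$, and $P'_t$ for $\zeta'$. Let $I_\sigma$ and $I'_\sigma$ be the ideals of $A[z]$ generated by the $P_t$ and by the $P'_t$. Then the components of $W_g$ and $W'_{g'}$ with $\nu_k=r$ are the subspaces
\begin{equation}\label{span}
\Alt\sum_\sigma\zeta_\sigma{\textstyle\bigwedge^r}I_\sigma\qquad\text{and}\qquad\Alt\sum_\sigma\zeta'_\sigma{\textstyle\bigwedge^r}I'_\sigma
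\end{equation}
of $\bigwedge_A^rA[z]$. Here $\bigwedge^rI$ is the $A$-span of the wedges of $r$ elements of $I$, and $\Alt$ now involves only the variables of $A$.

For $s\ne t$, the polynomial $\zeta(s,t)\Res_z(T_s,O_t)$ is proportional to $\gamma_{st}\zeta'(s,t)$, where $\gamma_{st}=\gamma_{ts}$ is the cancelled common factor. This is \eqref{zmut} for variables of different colours, and \eqref{gmut} for a pair containing $\bullet$. For equal colours it holds with $\gamma_{st}=1$, by \eqref{one}. The product $\gamma$ of the $\gamma_{st}$ over unordered pairs is symmetric in each colour, and for every $\sigma$
\begin{equation}\label{gamma}
\zeta_\sigma R_\sigma\in\FF^\times\gamma\,\zeta'_\sigma.
\end{equation}

\emph{Step 2: removing $E_\pm$.}
Division by $O$ gives $A[z]=OA[z]\oplus V$, where $V\cong A[z]/(O)$ consists of the polynomials of $z$-degree less than $\alpha$. Both ideals contain $O=P_0=P'_l$. Hence $I_\sigma=OA[z]\oplus J_\sigma$ and $I'_\sigma=OA[z]\oplus J'_\sigma$ with $J_\sigma,J'_\sigma\subseteq V$. The elements $z^jO$ are symmetric in the variables of $A$ of each colour. So the spaces \eqref{span}, summed over $r$, are $\bigwedge_\FF(O\FF[z])\otimes_\FF U$ and $U'\otimes_\FF\bigwedge_\FF(O\FF[z])$, where $U$ and $U'$ have the components
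$$U_r=\Alt\sum_\sigma\zeta_\sigma{\textstyle\bigwedge^r}J_\sigma,\qquad U'_r=\Alt\sum_\sigma\zeta'_\sigma{\textstyle\bigwedge^r}J'_\sigma\qquad(0\le r\le\alpha).$$
Up to a scalar, wedging with $z^jO$ is the left action of $\theta_{k,j}$ on $W_g$ and its right action on $W'_{g'}$. The two characters are therefore $E_+\chi(U)$ and, after applying $\phi$, $\phi(\chi(U'))E_-$. It remains to prove $\chi(U)=\phi(\chi(U'))$. Then $H_g$ is the sum of the $\chi(U)$ over all choices of the $\nu_i$.

\emph{Step 3: the lattices $J_\sigma$ and $J'_\sigma$ are dual.}
We have $O_tP_t=T_tP_{t-1}$ and $O_tP'_{t-1}=T_tP'_t$. Dividing by $O_t$ and using induction on $t$, upwards for $J_\sigma$ and downwards for $J'_\sigma$, we see that these modules are spanned over $A$ by the classes of
$$u_{t,a}=z^aP_t\quad\text{and}\quad u'_{t,a}=z^aP'_{t-1}\qquad(1\le t\le l,\ 0\le a<\deg_zO_t),$$
respectively. Each family has $\alpha$ members.

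Let $Q$ be the fraction field of $A$ and $V_Q=Q[z]/(O)$. All $\Res_z(T_s,O_t)$ are nonzero, so $T$ is invertible in $V_Q$. Let $\varepsilon(f)$, for $f\in V_Q$, be the coefficient of $z^{-1}$ in the expansion of $f/O$ at infinity. Put
$$\langle f,f'\rangle=\varepsilon(ff'T^{-1}).$$
This pairing does not depend on $\sigma$. Consider $\langle u_{t,a},u'_{j,b}\rangle$.
\begin{itemize}
\item If $j>t$, then $O$ divides $P_tP'_{j-1}$, and the pairing is zero.
\item If $j\le t$, then $T$ divides $P_tP'_{j-1}$, and the pairing lies in $A$.
\item If $j=t$, then $T_t=1$ by \eqref{one}, so $P_tP'_{t-1}=TO/O_t$. The pairing is the coefficient of $z^{-1}$ in $z^{a+b}/O_t$. It is $0$ for $a+b<\deg_zO_t-1$ and $1$ for $a+b=\deg_zO_t-1$.
\end{itemize}
So the Gram matrix has entries in $A$ and determinant $\pm1$. Thus $J_\sigma$ and $J'_\sigma$ are dual free lattices in $V_Q$.

The polynomials $z^aO_{t+1}\cdots O_l$, with $(t,a)$ as above, are monic of $z$-degrees $0,\dots,\alpha-1$. They form a basis of $V$ adapted to the filtration by the submodules $O_{t+1}\cdots O_lV$, whose quotients are $A[z]/(O_t)$. In this basis the matrix of the $u_{t,a}$ is block triangular. Its $t$th block is multiplication by $T_1\cdots T_t$ on $A[z]/(O_t)$. Its determinant is therefore $\pm R_\sigma$.

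Put $r'=\alpha-r$. Define a $Q$-linear isomorphism $\star:\bigwedge^rV_Q\to\bigwedge^{r'}V_Q$ by
$$f\wedge h=\langle h,\star f\rangle\;1\wedge z\wedge\dots\wedge z^{\alpha-1}\qquad\big(h\in{\textstyle\bigwedge^{r'}}V_Q\big),$$
with the pairing extended by determinants. The last two paragraphs show that $\star\bigwedge^rJ_\sigma=R_\sigma\bigwedge^{r'}J'_\sigma$ for every $\sigma$. Since $O$ and $T$ are symmetric, $\star$ commutes with $\Alt$. By \eqref{gamma}, we obtain an isomorphism
$$\gamma^{-1}\star:U_r\longrightarrow U'_{r'}.$$

\emph{Step 4: the gradings.}
We have $\alpha=[g_k]_++\sum_{j}[b_{kj}]_+\nu_j$. By \eqref{phig}, $\phi$ sends the weight of $U'_{r'}$ to $g+\sum_{j\ne k}\nu_jb_j+(\alpha-r')b_k$, which is the weight of $U_r$.

Put $e=d_k(\alpha+\beta-1)$ and $\eta=\sum_{j\ne k}d_j\nu_j$. Let $Z=\sum\deg\zeta(s,t)$, summed over ordered pairs of distinct elements of $\Sigma$, and define $Z'$ likewise. After the shift in Step 1, formula \eqref{vdeg} gives $f\in U_r$ and $f'\in U'_{r'}$ the $v$-degrees
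$$2\deg f-Z-re+\eta\qquad\text{and}\qquad2\deg f'-Z'-r'e+\eta.$$
By Step 1, $Z'=Z+d_k\alpha\beta-2\deg\gamma$. The pairing on $V_Q$ has degree $-e$. So for $f'=\gamma^{-1}\star f$,
$$\deg f'=\deg f-d_k\tbinom\alpha2+r'e-\deg\gamma.$$
The $v$-degree of $f'$ is then $2\deg f-Z-\alpha e+r'e+\eta$, which equals that of $f$.
\end{proof}

\begin{corollary}\label{inv}
If $\zeta$ and $\zeta'$ are reduced, then $g\in G$ if and only if $g'\in G'$. In that case $L_g=L'_{g'}$ in the skew field of fractions of $\T$.
\end{corollary}
\begin{proof}
The series $H_0$ has constant term $1$. It is supported on the monoid of all $\tB\nu$ with $\nu\in\NN^n$ and $\nu_k\le\sum_j[b_{kj}]_+\nu_j$, and $H_g$ is supported on finitely many translates of it. This monoid lies in both $\tB\NN^n$ and $\phi(\tB'\NN^n)$, so $H_gH_0^{-1}$ has the same meaning in both completions. By \eqref{ratio} and Proposition \ref{mut},
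$$\phi(L'_{g'})=H_gH_0^{-1},\qquad L_g=E_+\,\phi(L'_{g'})\,E_+^{-1}.$$
Since $X^{b_k}X^\mu=v^{2d_k\mu_k}X^\mu X^{b_k}$, conjugation by $E_+$ fixes $X^{e_i}$ for $i\ne k$ and sends $X^{\phi(e_k)}$ to $X'_k$.

Suppose $g'\in G'$. For large $j$, the element $Y=L'_{g'}(X'_k)^j$ involves only nonnegative powers of $X_k'$. So $Y\in\T$, and $L_g(X'_k)^j=Y$ in $\widehat\T$. Both $L_g$ and $X'_k$ have nonnegative coefficients, so no cancellation occurs and $L_g$ is a finite sum. Thus $g\in G$ and $L_g=L'_{g'}$. The converse follows because mutation is an involution.
\end{proof}

We say that $B$ is a \emph{triangular extension} of its principal submatrices $B_I$ and $B_J$ if $\{1,\dots,n\}=I\sqcup J$ and $b_{ij}\le0$ for all $i\in I$, $j\in J$. The class $\mathcal P$ is the smallest class of skew-symmetrizable matrices which contains the $1\times1$ zero matrix and is closed under mutations and triangular extensions.

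\begin{proposition}\label{nondeg}
A nondegenerate kernel exists in each of the following cases:
\begin{enumerate}
\item[(a)] $B\in\mathcal P$, and $\FF$ is any field;
\item[(b)] $n=3$, and $\FF=\mathbb C$;
\item[(c)] all $d_i/d_j$ are integral powers of a prime $p$, and $\FF=\overline{\FF}_p$.
\end{enumerate}
If $B$ is acyclic, every reduced kernel is nondegenerate.
\end{proposition}
\begin{proof}
(a) Call a series $Y$ with constant term $1$ \emph{unitary} if its coefficients lie in $\mathbb Q(v)$ and $Y\overline Y=1$. Such series form a group. Call a kernel unitary if $\chi(N)$ is. This property depends only on $B$, the $d_i$ and $\zeta$.

We claim that a unitary kernel is reduced. The coefficient of $X^{b_i}$ in $\chi(N)$ is $c_i=1/(v^{-d_i}-v^{d_i})$. For $i\ne j$, the space $N_{e_i+e_j}$ is the ideal generated by the coprime polynomials $\zeta_{ij}(x,y)$ and $\zeta_{ji}(y,x)$, of degrees $a$ and $b$, say. So the coefficient of $X^{b_i+b_j}$ in $\chi(N)$ is $c_ic_j(v^{a-b}+v^{b-a}-v^{a+b})$. As $\Lambda(b_i,b_j)=a-b$, its coefficient in $\chi(N)\overline{\chi(N)}$ is
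$$-c_ic_j(v^a-v^{-a})(v^b-v^{-b}).$$
This vanishes only if $ab=0$, which proves the claim.

The series
$$E_\pm=\exp\sum_{j\ge1}\frac{(-1)^{j-1}X^{\pm jb_k}}{j\,(v^{-jd_k}-v^{jd_k})}$$
are unitary. So the kernel in rank one is unitary. By Proposition \ref{mut} with $g=0$, a mutation of a unitary kernel is unitary. Hence unitary kernels are nondegenerate.

Let $B$ be a triangular extension. Extend unitary kernels for $B_I$ and $B_J$ in any way to a reduced kernel for $B$. For $i\in I$ and $j\in J$, the polynomial $\zeta_{ij}$ is constant. So $\theta_{j,s}*\theta_{i,r}$, with $r,s\ge0$, is a linear combination of products $\theta_{i,r'}*\theta_{j,s'}$ with $r',s'\ge0$. Thus the multiplication map $N_I\otimes N_J\to N$ from the two subalgebras is onto. It is injective because, up to scalars, it multiplies polynomials in disjoint sets of variables. Hence $\chi(N)=\chi(N_I)\chi(N_J)$ is unitary. This proves (a). It also proves the last assertion, since an acyclic matrix is built from rank one by triangular extensions alone.

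(b) Let $D=\operatorname{lcm}(d_1,d_2,d_3)$, and let $\Omega$ be the group of $D$th roots of unity. For $i\ne j$ put
$$\rho_{ij}(t)=\zeta_{ij}(t^{d_i},1)/\zeta_{ji}(1,t^{d_i}).$$
The numerator and denominator have no common root, and their degrees are $\deg\zeta_{ij}$ and $\deg\zeta_{ji}$. Call $\zeta$ \emph{balanced} if, for each $i\neq j$, all zeros and poles of $\rho_{ij}$ in $\mathbb C$ lie in $\Omega$, and its orders at any two points of $\Omega$ differ by at most one. The conditions for $(i,j)$ and $(j,i)$ agree, because $\rho_{ji}(t)\rho_{ij}(t^{-1})$ is a monomial. For a balanced kernel, $\rho_{ij}$ cannot have both a zero and a pole in $\mathbb C$. So balanced kernels are reduced.

Balanced kernels exist. For $b_{ij}>0$, let $l=\operatorname{lcm}(d_i,d_j)$, which divides $d_ib_{ij}$. Let $\omega$ be a root of unity of order $D/l$, and take
$$\zeta_{ij}=\prod_{a=1}^{d_ib_{ij}/l}\big(x^{l/d_i}-\omega^ay^{l/d_j}\big).$$
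Take all other entries equal to $1$.

It remains to show that mutation at $k$ preserves balance. Let $i,j$ be the other two indices. Mutation inverts $\rho_{ik}$ and $\rho_{jk}$. One of $R_{ij},R_{ji}$ is constant, say $R_{ji}$. Then $\rho_{ij}$ is multiplied by $R(t)=R_{ij}(t^{d_i},1)$, up to a constant. If $R(t)=0$, there is $u\in\Omega$ with $\zeta_{kj}(u^{d_k},1)=\zeta_{ik}(t^{d_i},u^{d_k})=0$. So $t/u\in\Omega$, and $t\in\Omega$.

Moreover, $R(\omega t)$ is proportional to $R(t)$ whenever $\omega^{d_i}=1$, $\omega^{d_j}=1$ or $\omega^{d_k}=1$. The first case is clear, the second follows from the homogeneity of $R_{ij}$, and the third from that of $\zeta_{ik}$. These $\omega$ generate $\Omega$. So $R$ is proportional to a power of $t^D-1$, and $\zeta'$ is balanced.

(c) Write $d_i=dp^{a_i}$ with $a_i\geq0$. For $l=\max(d_i,d_j)$, the polynomial $u_{ij}=x^{l/d_i}-y^{l/d_j}$ is irreducible, with zero set $\{(t^{p^{a_i}},t^{p^{a_j}})\mid t\in\FF\}$. As $l$ divides $d_ib_{ij}$, there is a reduced kernel in which each $\zeta_{ij}$ is a power of $u_{ij}$.

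If $R_{ij}(x,y)=0$, then $u_{ik}(x,z)=u_{kj}(z,y)=0$ for some $z$. Since $t\mapsto t^{p^{a_k}}$ is injective on $\FF$, this forces $u_{ij}(x,y)=0$. So $R_{ij}$ is proportional to a power of $u_{ij}$. By \eqref{zmut}, $\zeta'$ is again reduced and of the same form.
\end{proof}

We can now prove the multiplication theorem.

\begin{theorem}\label{main}
Suppose that $B\in\mathcal P$, or that $n=3$, or that all $d_i/d_j$ are integral powers of one prime. Choose a nondegenerate kernel, and let $\LL=\{L_g\mid g\in G\}$ be given by \eqref{Lg}.
\begin{enumerate}
\item For all $g,h\in G$ there is a finite expansion
$$L_gL_h=q^{\frac12\Lambda(g,h)}L_{g+h}+\sum_{0\ne\nu\in\NN^n}c_{g,h}^{\,\nu}\,L_{g+h+\tB\nu},\qquad c^{\,\nu}_{g,h}\in\NN[q^{\pm\frac12}],$$
in which only elements of $\LL$ occur.
\item The set $\LL$ is unchanged when the seed and the kernel are mutated. It contains every cluster monomial.
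\item The set $\LL$ is a $\ZZ[q^{\pm\frac12}]$-basis of an algebra lying between $\A$ and $\U$. In particular, it is a basis of $\A$ whenever $\A=\U$.
\end{enumerate}
The same holds for any compatible pair which has a nondegenerate kernel.
\end{theorem}
\begin{proof}
The kernel exists by Proposition \ref{nondeg}. Part (1) follows from Proposition \ref{prod} and the form \eqref{Lg} of the $L_g$. Corollary \ref{inv} gives the invariance in (2). A cluster monomial is an element $L_g$ for its own seed, so it lies in $\LL$. The $L_g$ are linearly independent because their lowest exponents are distinct. Their span is an algebra by (1). By (2), it contains $\A$ and lies in the torus of every seed.
\end{proof}

\begin{corollary}
Under the hypotheses of Theorem \ref{main}, the Laurent expansion of any element of $\LL$ in any seed has coefficients in $\NN[q^{\pm\frac12}]$. This applies in particular to all quantum cluster variables.
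\end{corollary}
\begin{proof}
By Theorem \ref{main}(2), the expansion in any seed is the character of a finite-dimensional graded space $W_g^\circ$ attached to that seed.
\end{proof}

\section{Acyclic seeds and triangular bases}

Let $B$ be acyclic, numbered so that $b_{ij}\ge0$ for $i<j$, and let $\zeta$ be any reduced kernel. For $\nu\in\NN^n$, let $\Sym_\nu$ be the graded ring of polynomials in the $x_{i,a}$ which are symmetric in each colour. Put
$$\Delta=\prod_i\prod_{a<b}(x_{i,a}-x_{i,b}),\qquad K=\prod_{i<j}\prod_{a,b}\zeta_{ij}(x_{i,a},x_{j,b}).$$
Expand each factor of $K^{-1}$ at $x_{j,b}=\infty$. For $f\in\Sym_\nu$, let $\int_{g,\nu}f$ be the coefficient of $\prod_{i,a}x_{i,a}^{-a}$ in $f\Delta x^gK^{-1}$. This functional is concentrated in degree
$$s=\deg K-\sum_id_i\nu_i(\nu_i+g_i).$$
Let $m_{g,\nu}(r)$ be the rank of the pairing $(f,f')\mapsto\int_{g,\nu}ff'$ between the parts of $\Sym_\nu$ of degrees $r$ and $s-r$.

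\begin{theorem}\label{acyc}
If $B$ is acyclic, then $G=\ZZ^m$, and $\LL$ is a bar-invariant basis of $\A$ which contains the cluster monomials and has positive structure constants. The Laurent coefficients and the structure constants are determined by
\begin{gather}
\ell_{g,\nu}=\sum_{r=0}^{s}m_{g,\nu}(r)\,v^{2r-s},\label{rank}\\
c^{\,\nu}_{g,h}=\sum_{\lambda+\kappa=\nu}v^{\Lambda(g+\tB\lambda,\,h+\tB\kappa)}\ell_{g,\lambda}\ell_{h,\kappa}-\sum_{\lambda<\nu}c^{\,\lambda}_{g,h}\,\ell_{g+h+\tB\lambda,\,\nu-\lambda},\label{rec}
\end{gather}
where $c^{\,0}_{g,h}=v^{\Lambda(g,h)}$.
\end{theorem}
\begin{proof}
The monoid $G$ contains all $e_i$, and $-e_i$ for $i>n$. It contains $-e_k+[-b_k]_+$ by Corollary \ref{inv}, since this vector mutates to $e_k$. The vector $[-b_k]_+$ is supported on indices greater than $k$. Descending induction gives $-e_k\in G$ for all $k$, so $G=\ZZ^m$.

As $\A=\U$, Theorem \ref{main} shows that $\LL$ is a basis of $\A$. Comparing Laurent coefficients in Theorem \ref{main}(1) gives \eqref{rec}. Bar-invariance follows from \eqref{rank}, because $m_{g,\nu}(r)=m_{g,\nu}(s-r)$. It remains to prove \eqref{rank}.

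Words with weakly decreasing colours show that $N_\nu=\bigotimes_i\bigwedge^{\nu_i}\FF[x]=\Sym_\nu\Delta$. So the $\nu$-component of $W_g^\circ$ is a quotient of $\Sym_\nu\Delta x^g$. By Lemma \ref{free}, the right module $\Sh/W_g$ is free. Hence $W_g$ is a direct summand of $\Sh$, and $W_g^\circ\to\Sh^\circ$ is injective.

We next compute $\Sh_\nu^\circ$. Put $T_i(z)=\prod_{j<i}\prod_a\zeta_{ji}(x_{j,a},z)$ and $K_i=\prod_aT_i(x_{i,a})$, so that $K=K_1\cdots K_n$. The $\nu$-component of $\Sh*N_+$ is $M_1+\dots+M_n$. Here $M_i$ is spanned by the elements obtained from $\Sh_{\nu-e_i}$ by wedging the $i$th factor with $z^rT_i(z)$, for $r\ge0$.

Let $C_i$ be the quotient of $\Sh_\nu$ in which $\FF[x^{\pm1}]$ is replaced by $\FF[x^{\pm1}]/\FF[x]$ in the first $i$ factors. The non-leading coefficients of $T_i$ act locally nilpotently on $C_{i-1}$. So multiplication by $K_i$ is an automorphism of $C_{i-1}$, and the same holds with $\nu-e_i$ in place of $\nu$. It therefore maps the span of the wedges with the $z^r$ onto the span of the wedges with the $z^rT_i$.

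Thus $K_i^{-1}$, followed by the projection, is a surjection $C_{i-1}\to C_i$ whose kernel is the latter span. This span is the image of $M_i$ under the preceding surjections, since those are linear over symmetric polynomials and affect only the first $i-1$ factors. We obtain $\Sh_\nu^\circ\cong C_n$. The isomorphism sends $f$ to the part of $fK^{-1}$ in which all exponents are negative.

Finally, $C_n$ is the graded dual of $\Sym_\nu\Delta$: pair $c\in C_n$ with $\Alt(u)$ by taking the coefficient of $\prod x_{i,a}^{-1}$ in $uc$. Take $u=f'\prod x_{i,a}^{a-1}$ with $f'\in\Sym_\nu$. We see that $f\Delta x^g$ vanishes in $\Sh^\circ$ exactly when $\int_{g,\nu}ff'=0$ for all $f'$. By \eqref{vdeg}, the $v$-degree of $f\Delta x^g$ is $2\deg f-s$. This proves \eqref{rank}.
\end{proof}

We return to the algebra $\A_q(1,4)$ of \cite{BCDX}, for which
$$\Lambda=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad B=\begin{pmatrix}0&1\\-4&0\end{pmatrix},\qquad(d_1,d_2)=(4,1).$$
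Put $\delta=(-1,2)$ and
$$X_\delta=X^{(-1,2)}+X^{(-1,-2)}+(v+v^{-1})X^{(0,-2)}+X^{(1,-2)}.$$
The Chebyshev polynomials are given by $F_0=1$, by $F_r(t+t^{-1})=t^r+t^{-r}$ for $r\ge1$, and by $S_r(t+t^{-1})=\sum_{j=0}^rt^{r-2j}$. We use two facts from \cite{CDS,BCDX}. The cluster monomials and the $F_r(X_\delta)$ form a basis $\mathcal B$. The shift $X_j\mapsto X_{j+2}$ of the cluster variables is an automorphism $\sigma_2$ which fixes $X_\delta$.

\begin{proposition}\label{a22}
Take $\FF=\mathbb Q$, $\zeta_{12}=y^4-x$ and $\zeta_{21}=1$. Then $\LL$ consists of the cluster monomials and the elements
$$L_{(2r-1)\delta}=S_{2r-1}(X_\delta),\qquad L_{2r\delta}=S_r\big(F_2(X_\delta)\big)\qquad(r\ge1).$$
\end{proposition}
\begin{proof}
For $g=\delta$, the nonzero coefficients \eqref{rank} occur at $\nu=(0,0)$, $(1,0)$, $(1,1)$, $(1,2)$, and equal $1$, $1$, $v+v^{-1}$, $1$. So $L_\delta=X_\delta$.

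Mutation at $1$ and then at $2$ restores $(\Lambda,B,\zeta)$, so $\sigma_2$ permutes $\LL$. It therefore permutes the finitely many elements of $\LL$ occurring in $X_\delta^r$, one of which is $L_{r\delta}$. So a power of $\sigma_2$ fixes $L_{r\delta}$. Nonconstant cluster monomials have infinite orbits, and expanding in $\mathcal B$ shows that $L_{r\delta}=P(X_\delta)$ for a polynomial $P$.

The exponents $\mu$ of $X_\delta$ satisfy $2\mu_1+\mu_2\le0$, with equality only for $\pm\delta$. Keeping the terms on this line gives
$$P(t+t^{-1})=\sum_j\ell_{r\delta,(j,2j)}\,t^{r-2j}.$$
For $g=r\delta$ and $\nu=(j,2j)$ we have $s=0$. So the coefficient is $1$ or $0$, according as $\int_{g,\nu}1$ is nonzero or zero. It is $0$ for $j>r$.

Let $j\le r$, put $a=r-j$, and let $\kappa$ be the rectangular partition $(a^j)$. Expand $K^{-1}$ by the Cauchy identity. Only the Schur polynomial $s_\kappa$ in the variables of colour $1$ contributes. We find that $\pm\int_{g,\nu}1$ is the coefficient of $s_{((2a)^{2j})}(u)$ in $s_\kappa(u_1^4,\dots,u_{2j}^4)$.

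Let $\varphi$ be the adjoint of $f(u)\mapsto f(u_1^2,u_2^2,\dots)$ for the Hall inner product. It is a ring homomorphism. By Littlewood's formula \cite[I.5, Example 24]{Mac}, if $\lambda$ has empty $2$-core and $2$-quotient $(\lambda^0,\lambda^1)$, then $\varphi(s_\lambda)=\pm s_{\lambda^0}s_{\lambda^1}$. The partition $((2a)^{2j})$ has empty $2$-core and $2$-quotient $(\kappa,\kappa)$. Hence
$$\textstyle\int_{g,\nu}1=\pm\langle s_\kappa,\varphi(s_\kappa)^2\rangle.$$

If $a$ and $j$ are odd, then $|\kappa|$ is odd and $\varphi(s_\kappa)=0$. If $j$ is even, then $\kappa$ has empty $2$-core, and its $2$-quotient consists of the rectangles with $j/2$ rows of lengths $\lceil a/2\rceil$ and $\lfloor a/2\rfloor$. The product of their Schur functions contains $s_{(a^{j/2})}$, whose square contains $s_\kappa$. So the inner product is nonzero. The case of even $a$ follows from the symmetry $t\leftrightarrow t^{-1}$.

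Thus $\ell_{r\delta,(j,2j)}=1$ for $0\le j\le r$, unless $j$ and $r-j$ are both odd, when it is $0$. This gives the stated formulas. These elements and the cluster monomials span $\A_q(1,4)$, so they exhaust $\LL$.
\end{proof}

\begin{corollary}
Let $Y$ be any product of elements of $\LL$ in $\A_q(1,4)$, for example of any number of cluster variables. Then the coefficients of $Y$ in $\mathcal B$ lie in $\NN[q^{\pm\frac12}]$. If $a_r$ is the coefficient of $F_r(X_\delta)$, then moreover
$$a_r-a_{r+2}\in\NN[q^{\pm\frac12}]\quad(r\text{ odd}),\qquad a_r-a_{r+4}\in\NN[q^{\pm\frac12}]\quad(r\text{ even}).$$
\end{corollary}
\begin{proof}
By Proposition \ref{a22}, $L_{r\delta}$ is the value at $X_\delta$ of $F_r+F_{r-2}+\cdots$ for odd $r$, and of $F_r+F_{r-4}+\cdots$ for even $r$. So the displayed differences are the coefficients of the $L_{r\delta}$ in $Y$. Now apply Theorem \ref{main}(1).
\end{proof}

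Finally, we show that Theorem \ref{acyc} does not hold with the triangular basis in place of $\LL$.

\begin{proposition}
The triangular basis of $\A_q(2,3)$ has a structure constant outside $\NN[q^{\pm\frac12}]$.
\end{proposition}
\begin{proof}
Keep $\Lambda$ as above and take $b_{12}=2$, $b_{21}=-3$. The neighbouring cluster variables are $X_3=X^{(-1,0)}+X^{(-1,3)}$ and $X_0=X^{(0,-1)}+X^{(2,-1)}$. Consider the standard monomial
$$Y=v^{-6}X_3^2X_0^3=\sum_{i,j}v^{-6ij}\genfrac[]{0pt}{}{3}{i}_{v^2}\genfrac[]{0pt}{}{2}{j}_{v^3}X^{(2i-2,\,3j-3)},$$
where the quantum binomial coefficients are the bar-invariant ones.

We use the following properties of the triangular basis $\{C_u\}$; see \cite{BZ14} and \cite[Sections 4 and 5]{LLRZ}, where $v$ is inverted. It contains the cluster monomials. Each $C_u$ is bar-invariant, and equals $X^u$ plus terms with other exponents in $u+(2\NN\times3\NN)$. Finally, $Y=C_{(-2,-3)}+\sum_up_uC_u$ with $p_u\in v^{-1}\ZZ[v^{-1}]$.

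Only the vectors $u=(2i-2,3j-3)$ with $i,j\geq0$ can occur. For $ij=0$, the coefficient of $X^u$ in $Y$ is bar-invariant. By induction, $p_u$ is then bar-invariant, and hence zero. Therefore $p_{(0,0)}$ differs by a bar-invariant polynomial from the constant term of $Y$, which is
$$v^{-6}(v^4+1+v^{-4})(v^3+v^{-3})=v+v^{-3}+v^{-5}+v^{-7}+v^{-9}+v^{-13}.$$
So $p_{(0,0)}=-v^{-1}+v^{-3}+v^{-5}+v^{-7}+v^{-9}+v^{-13}$. Thus the product of the basis elements $X_3^2$ and $X_0^3$ is not positive.
\end{proof}

\end{document}
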